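\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\DeclareMathOperator{\ANR}{ANR}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\inti}{int}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\dd}{\partial}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremB*}{Theorem B}
\newtheorem*{theoremC*}{Theorem C}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Spheres as boundary: dimension four and torsion]
{On hyperbolic groups with spheres as boundary: dimension four and torsion}
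\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using a recent counterexample to four-dimensional surgery, we construct a
torsion-free hyperbolic group with boundary $S^3$ that is not the fundamental
group of a closed aspherical manifold. This decides the last open dimension
of a question of Gromov. For $n=6,10,14,\dots$ we also construct hyperbolic
groups with torsion and with boundary $S^{n-1}$ that act properly and
cocompactly on no contractible manifold.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a torsion-free hyperbolic group whose boundary $\dd G$ is
homeomorphic to $S^{n-1}$. Gromov~\cite[page~192]{Gromov} asked whether $G$
must be the fundamental group of a closed aspherical $n$-manifold.
Bartels-L\"uck-Weinberger~\cite[Theorem~A]{BLW} proved this for $n\ge6$, and
Ferry-L\"uck-Weinberger~\cite[Section~2]{FLW} state, without details, that
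their methods cover $n=5$. The case $n=2$ is classical~\cite{CJ,Gabai}.
The case $n=3$ is part of Cannon's Conjecture, which is proved in the recent
preprint~\cite{OCannon}. We show that in the remaining dimension the answer
is negative.

\begin{theoremA*}
There is a torsion-free hyperbolic group $G$ with $\dd G\cong S^3$ that is
not the fundamental group of any closed aspherical topological manifold,
nor of any closed aspherical homology $\ANR$-manifold.
\end{theoremA*}

In particular, the theorem that realizability by a manifold depends only on
the boundary~\cite[Theorem~B]{BLW} does not extend to dimension four.
We supply a proof for $n=5$ in Section~\ref{sec:five}. Together with the
results quoted above, this gives the exact range of
\cite[Theorem~A]{BLW}.

\begin{corollary*}
For an integer $n\ge1$ the following are equivalent:
\begin{enumerate}[(i)]
\item every torsion-free hyperbolic group with boundary $S^{n-1}$ is the
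      fundamental group of a closed aspherical topological manifold;
\item $n\ne4$.
\end{enumerate}
\end{corollary*}

One input to Theorem~A comes from a preprint. It is OpenAI's example of a
four-dimensional Poincar\'e pair with free fundamental group that is not
realized by a manifold~\cite{OPD}, which in turn rests on~\cite{OTensor}.
We quote it as Theorem~\ref{thm:chamber} and do not reprove it.
Independently of that example, we prove that a positive answer to Gromov's
question for $n=4$ would allow one to surger away hyperbolic pairs in
$4$-manifolds with arbitrary fundamental group (Theorem~\ref{thm:reduction}).
In~\cite{OPD} the example is turned, by a different argument, into a
Poincar\'e duality group that is not a manifold group. That theorem makes no
assertion about hyperbolicity or about a boundary at infinity.

Our second result shows that in high dimensions the hypothesis that $G$ is
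torsion-free cannot be removed. It does not depend on these preprints.

\begin{theoremB*}
Let $n\ge6$ and $n\equiv2\bmod4$. There is a hyperbolic group $G$ with
$\dd G\cong S^{n-1}$ that has a torsion-free subgroup of index two and does
not act properly and cocompactly on any contractible manifold.
\end{theoremB*}

This answers the second question in~\cite[Section~6]{BLW}, which we read as
a question about cocompact actions. (Equivalently, the manifold is to have
dimension $n$.) We do not decide the other dimensions $n\ge5$.
Block-Weinberger~\cite{BW} used Cappell's UNil-groups and hyperbolization to
disprove Nielsen realization for aspherical manifolds. Our obstruction is of
the same kind, and the new point is that the boundary is a sphere.

Both theorems are deduced from a realization theorem for actions on spheres.
If a hyperbolic group $\Gamma$ acts properly and cocompactly on a locally
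compact space $X$, we write $\overline X=X\cup\dd\Gamma$ for the
compactification in~\cite[Section~2]{BLW}. For an isometric action on a proper
geodesic space this is the Gromov compactification.

\begin{theoremC*}
Let $n\ge4$, let $N$ be a closed $\PL$-manifold of dimension $n-1$, and let
$\Omega\to N$ be a connected regular covering whose deck group $\Gamma$ is
infinite and hyperbolic. Assume that $\overline\Omega\cong S^{n-1}$.
Then $\Gamma$ is a subgroup of a hyperbolic group $G$ such that
\begin{enumerate}[(i)]
\item there is a retraction $G\to\Gamma$ with torsion-free kernel;
\item there is a $\Gamma$-equivariant homeomorphism
      $\dd G\to\overline\Omega$ that is the identity on $\dd\Gamma$.
\end{enumerate}
\end{theoremC*}

A manifold model for $G$ yields a filling of the action on
$\overline\Omega$, so it suffices to find actions that cannot be filled.
For Theorem~A we use the actions of free groups on $S^3$ introduced by
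Freedman~\cite{Freedman}, who showed that extending them over the ball is
equivalent to four-dimensional surgery. For Theorem~B we use an action of the
infinite dihedral group coming from Cappell~\cite{Cappell}.
The group in Theorem~C is obtained by relative strict
hyperbolization~\cite{CD,DJW,Belegradek}. The work lies in identifying its
boundary. For this we extend the method of
Davis-Januszkiewicz~\cite[Section~3]{DJ} (see also~\cite{Swiatkowski})
to complexes with non-compact links.

\section{Cell-like maps and shadows}

Manifolds are topological and have empty boundary unless a boundary is
mentioned. A finite-dimensional compact metric space is \emph{cell-like} if it
has the shape of a point. A map is \emph{cell-like} if it is proper and its
point preimages are cell-like. A \emph{near-homeomorphism} is a uniform limit
of homeomorphisms. We use two classical results.

\begin{theorem}\label{thm:approx}
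\begin{enumerate}[(i)]
\item Let $f\colon X'\to X$ be a proper map of locally compact separable
metric spaces. Let $U\subseteq X$ be open, and assume that $f^{-1}(U)\to U$ is
a cell-like map of $m$-manifolds, $m\ge3$. Then $f$ is a uniform limit of proper
maps that agree with $f$ outside $f^{-1}(U)$ and map $f^{-1}(U)$
homeomorphically onto $U$.
\item If the bonding maps of an inverse sequence of compact metric spaces are
near-homeomorphisms, then so are the projections from the limit.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The map $f^{-1}(U)\to U$ can be approximated by homeomorphisms with error
below any given positive continuous function on $U$. See~\cite{SiebCE},
together with the Poincar\'e Conjecture if $m=3$, and~\cite{QuinnIII} if
$m=4$. Choose a function that tends to zero at the frontier of $U$.
\\ (ii) This is Brown's theorem~\cite{Brown}, see also~\cite{Ancel}.
\end{proof}

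By a \emph{polyhedron} we mean a simplicial complex built from finitely many
isometry types of simplices of constant curvature $\kappa=\pm1$. It need not be
locally finite. Our reference is~\cite[Chapters~I.5, I.7 and~II.5]{BH}.

\begin{lemma}\label{lem:level}
Let $K$ be a piecewise hyperbolic polyhedron that is a $\PL$ $n$-manifold away
from its vertices. Let $\phi\colon K\to\IR$ be continuous and convex on each
simplex. If $r$ is not the minimum of $\phi$ on any simplex, then
$\phi^{-1}(r)$ is an $(n-1)$-manifold.
\end{lemma}

\begin{proof}
Call a simplex \emph{high} if $\phi>r$ on it and \emph{low} otherwise. Choose an
interior point in every simplex, with $\phi<r$ if the simplex is low, and form
the corresponding derived subdivision. Each of its simplices is a join
$\alpha*\beta$, where the vertices of $\alpha$ come from high simplices and those
of $\beta$ from low ones. We have $\phi>r$ on $\alpha$, because $\alpha$ lies in a
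high simplex, and $\phi<r$ on $\beta$ by convexity. By convexity again, $\phi$
takes the value $r$ exactly once on each geodesic segment from $\alpha$ to
$\beta$. Sliding along these segments identifies $\phi^{-1}(r)$ with the frontier
of a derived neighborhood of the union of the high simplices. This frontier
misses the vertices of $K$ and is a $\PL$ $(n-1)$-manifold.
\end{proof}

Let $K$ be a $\CAT(\kappa)$ polyhedron. The space of directions $L_q$ at a point
$q$, with its length metric, is a $\CAT(1)$ polyhedron. It is a $\PL$-sphere if
$K$ is a $\PL$-manifold near $q$. A \emph{conical ball} about $q$ is a closed ball
of radius less than $\pi/2$ that lies in the open star of $q$ and is isometric to
the corresponding ball in the $\kappa$-cone over $L_q$. Every point is the center
of a conical ball.

For $x\ne y$ and $s\ge d(x,y)$, with $s<\pi$ if $\kappa=1$, define the
\emph{shadow}
\[
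 \Sh(x,y,s):=\{w\in K\mid d(x,w)=s,\ y\in[x,w]\}.
\]
Its points correspond to the geodesic extensions of $[x,y]$ of total length $s$.

\begin{lemma}\label{lem:local}
Let $s=d(x,y)+t$ with $t>0$. Assume that the closed $2t$-ball about $y$ lies in a
conical ball about $q$. Then one of the following holds:
\begin{enumerate}[(a)]
\item $\Sh(x,y,s)$ is a point, and the extension does not meet $q$ at a time
      in $[s-t,s)$;
\item every extension meets $q$ at a time in $[s-t,s)$, and the outgoing
      direction identifies $\Sh(x,y,s)$ with $L_q\setminus B(\xi,\pi)$, where
      $\xi$ is the direction from $q$ to $x$;
\item no extension meets $q$ after time $s-t$, and $\Sh(x,y,s)$ is homeomorphic
      to a shadow in $L_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Local geodesics (of length less than $\pi$ if $\kappa=1$) are geodesics, so only
the germ of $[x,y]$ at $y$ matters, and we may work in the cone. If the germ is
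radial, then the extension is radial and unique until it reaches $q$. From $q$
it can continue radially in exactly the directions at distance at least $\pi$
from $\xi$. This gives (a) or (b).

Otherwise an extension of the germ misses $q$ and projects to a geodesic of
length less than $\pi$ in $L_q$. The cone over this geodesic is a sector in the
model plane of curvature $\kappa$, and in it the extension is a line segment
determined by the germ. So the radial coordinate of the end point and the length
of the projection are the same for all extensions. Conversely, each geodesic
extension of the projected germ of this length spans such a sector and so gives
an extension. This is (c).
\end{proof}

By~\cite[Lemma~3b.1]{DJ}, an open ball $B(\xi,\pi)$ in a compact $\CAT(1)$
polyhedron that is a $\PL$-manifold is homeomorphic to Euclidean space. The same
holds in a covering of such a polyhedron, because the open $\pi$-balls of the
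covering project homeomorphically. The complement of an open cell in a sphere of
the same dimension is cell-like: by the Schoenflies Theorem it is a decreasing
intersection of balls.

\begin{lemma}\label{lem:shadow}
Shadows in a locally finite $\CAT(1)$ polyhedron $L$ that is a $\PL$-manifold are
cell-like.
\end{lemma}

\begin{proof}
We use induction on $\dim L$. In dimension one shadows are points. In general,
closed balls in $L$ are compact. So for given $x$ and $s$ there is $t_0>0$ such
that the hypothesis of Lemma~\ref{lem:local} holds for all $t\le t_0$ at all
points within distance $s$ of $x$. If $d(x,y)\le s'<s''\le s$ and $s''-s'\le t_0$,
then geodesic contraction $\Sh(x,y,s'')\to\Sh(x,y,s')$ has point preimages as in
that lemma. They are cell-like, in case (b) by the preceding paragraph and in
case (c) by induction. A cell-like map of finite-dimensional compacta is a shape
equivalence~\cite{Sher}. Finitely many such maps lead from $\Sh(x,y,s)$ to the
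point $y$.
\end{proof}

\section{Hyperbolic groups with prescribed boundary}

In this section $N$, $\Omega$ and $\Gamma$ are as in Theorem~C.

Apply strict hyperbolization~\cite[Theorem~7.6]{CD} to the suspension of a
triangulation of $N$. The result is a compact, piecewise hyperbolic, locally
$\CAT(-1)$ polyhedron $Q$ with a face-preserving map to the suspension. Let $Q_0$
be the finite set of vertices over the two suspension points. Hyperbolization
preserves links up to $\PL$-homeomorphism. Hence $Q\setminus Q_0$ is a $\PL$
$n$-manifold, and the link of each point of $Q_0$ is identified with $N$. The map
$Q\setminus Q_0\to N\times\IR\to N$ is face-preserving, so on a small sphere about
such a point it is homotopic to this identification. Passing to a component, we
may assume that $Q$ is connected.

Pull back $\Omega\to N$ to a $\Gamma$-covering of $Q\setminus Q_0$ and let $Q'$ be
its metric completion. Over each point of $Q_0$ it has one point, which is fixed
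by $\Gamma$ and has link $\Omega$. This link is $\CAT(1)$: it is locally $\CAT(1)$,
and a closed geodesic of length less than $2\pi$ would project to a closed local
geodesic of the same length in the $\CAT(1)$ link downstairs. So the universal
covering $Y$ of $Q'$ is a $\CAT(-1)$ polyhedron.

Let $G$ be the group of all lifts to $Y$ of elements of $\Gamma$, and let
$\calv\subset Y$ be the preimage of $Q_0$. Then $Y/G=Q$, and $G$ acts freely on
$Y\setminus\calv$. For $v\in\calv$ the stabilizer $G_v$ maps isomorphically to
$\Gamma$ and acts on $L_v$ as $\Gamma$ acts on $\Omega$. Fix $o\in\calv$ and
identify $G_o=\Gamma$ and $L_o=\Omega$. Then $G\to\Gamma$ is a retraction. Its
kernel acts freely on a complete $\CAT(-1)$ space and is therefore torsion-free.

For a vertex $v$ let $\log_v\colon Y\setminus\{v\}\to L_v$ send $y$ to the direction
of $[v,y]$. The $\CAT(-1)$ inequality gives:
\begin{enumerate}[(L1)]
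\item if $v\notin[x,y]$, then $d_{L_v}(\log_vx,\log_vy)<\pi$;
\item $\log_v$ multiplies the speed of a path at a point $y$ by at most
      $1/\sinh d(v,y)$.
\end{enumerate}

\begin{lemma}
The group $G$ is hyperbolic.
\end{lemma}

\begin{proof}
The $1$-skeleton of $Y$ is quasi-isometric to $Y$, hence hyperbolic. It has
finitely many orbits of edges, with finite stabilizers. Consider a circuit of
length $m$ through a vertex $v$. Its edges that do not contain $v$ keep a definite
distance from $v$. By (L2), the distance in $L_v$ between its two edges at $v$ is
bounded in terms of $m$. Since links are locally finite, each edge lies in only
finitely many circuits of length $m$. Thus the $1$-skeleton is fine, and $G$ is
hyperbolic relative to the groups $G_v$, $v\in\calv$~\cite{Bowditch}. These groups
are hyperbolic, so $G$ is hyperbolic by~\cite[Corollary~2.41]{Osin}.
\end{proof}

Our model for $\dd G$ is the set
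\[
 Z:=\{\text{geodesic rays in $Y$ starting at }o\}\ \sqcup\
 \{(v,\lambda)\mid v\in\calv,\ \lambda\in\dd L_v\}.
\]
We think of $(v,\lambda)$ as the geodesic $[o,v]$, leaving $v$ in the ideal
direction $\lambda$. We will give $Z$ the topology of an inverse limit.

Choose $\rho>0$ such that the $10\rho$-balls about the points of $\calv$ are conical
and pairwise disjoint. Since $Y/G$ is compact, there is $t_0\in(0,\rho)$ such that
every closed $2t_0$-ball lies in a conical ball. Choose $0<r_0<r_1<\cdots$ tending
to infinity, with $r_0<\rho$ and $r_{k+1}-r_k<t_0$, and avoiding the countably many
distances from $o$ to simplices of $Y$. By Lemma~\ref{lem:level}, the sphere $S_k$
of radius $r_k$ about $o$ is an $(n-1)$-manifold. It contains no vertex.

Let $v\in\calv$ satisfy $r_k<d(o,v)<r_{k+1}$, and put $\xi_v:=\log_vo$. The points
of $S_{k+1}$ whose geodesic to $o$ passes through $v$ form a closed subset
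homeomorphic to $L_v\setminus B(\xi_v,\pi)$. The part of it at distance greater than
$\pi$ from $\xi_v$ is open in $S_{k+1}$. Add $\dd L_v$ to this part, using the
topology of $\overline{L_v}$. Doing so for all such $v$ gives a space
$\widehat S_{k+1}$ that contains $S_{k+1}$ as an open subset. It is an
$(n-1)$-manifold because $\overline{L_v}\cong\overline\Omega$ is one. Geodesic
contraction towards $o$ defines a continuous map
\[
 p_k\colon\widehat S_{k+1}\to S_k,
\]
which sends $\dd L_v$ to the point where $[o,v]$ crosses $S_k$.

\begin{lemma}\label{lem:celllike}
The map $p_k$ is cell-like.
\end{lemma}

\begin{proof}
Let $y\in S_k$, and let the closed $2t_0$-ball about $y$ lie in a conical ball
about $q$. This conical ball contains no point of $\calv$ except possibly $q$.

To prove properness, let $p_k(y_i)\to y$. For large $i$ the segment joining
$p_k(y_i)$ to $y_i$ (or to its vertex, if $y_i$ is an added point) lies in the
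conical ball. If $q\notin\calv$, this ball is compact and $(y_i)$ has a convergent
subsequence. Let $q\in\calv$. If infinitely many of the segments contain $q$, the
corresponding $y_i$ lie in the compact set $\overline{L_q}\setminus B(\xi_q,\pi)$.
Otherwise, by (L1), $\log_qy_i$ is eventually within $\pi$ of the convergent
sequence $\log_qp_k(y_i)$. Then the $y_i$ lie in a compact subset of $Y$. In both
cases a subsequence converges.

Now apply Lemma~\ref{lem:local} to $\Sh(o,y,r_{k+1})$. In case (a), $p_k^{-1}(y)$ is
a point. In case (c) it is a shadow in $L_q$, which is cell-like by
Lemma~\ref{lem:shadow}. In case (b) it is the complement of the open cell
$B(\xi,\pi)$ in $L_q$ if $q\notin\calv$, and in $\overline{L_q}$ if $q\in\calv$. Both of
these spaces are spheres, so the complement is cell-like.
\end{proof}

We define compact metrizable spaces $Z_k$, containing $S_k$ as an open subset, by
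induction. Put $Z_0:=\overline{L_o}=\overline\Omega$ and identify $S_0$ with $L_o$. Put
\[
 Z_{k+1}:=\widehat S_{k+1}\sqcup(Z_k\setminus S_k),
\]
and extend $p_k$ by the identity to a map $Z_{k+1}\to Z_k$. Give $Z_{k+1}$ the topology
generated by the open subsets of $\widehat S_{k+1}$ and the preimages of the open
subsets of $Z_k$. It is Hausdorff with a countable base, and it is compact because
$\widehat S_{k+1}\to S_k$ is proper. As a set, $\varprojlim Z_k$ is $Z$. We give $Z$ this
topology. All these constructions are $\Gamma$-equivariant, and
$\dd\Gamma=\dd L_o$ is a subset of $Z$. If $z_i\to z$ in $Z$, then:
\begin{enumerate}[(Z1)]
\item if $z$ is a ray and $s>0$, then the geodesic underlying $z_i$ is eventually
      longer than $s$, and $z_i(s)\to z(s)$;
\item if $z=(v,\lambda)$, then the geodesic underlying $z_i$ eventually contains
      $v$, and its outgoing direction at $v$, ordinary or ideal, tends to $\lambda$
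      in $\overline{L_v}$.
\end{enumerate}

\begin{proposition}\label{prop:Z}
There is a $\Gamma$-equivariant homeomorphism $Z\to\overline\Omega$ that is the
identity on $\dd\Gamma$.
\end{proposition}

\begin{proof}
The projection $Z_k\to\overline\Omega$ is bijective over $\dd\Gamma$. So
$Z_k\setminus\dd\Gamma$ maps properly to $\Omega$, and $\Gamma$ acts on it freely,
properly and cocompactly. Let $N_k$ be the quotient. Over the open set
$S_k/\Gamma$ the map $N_{k+1}\to N_k$ is a cell-like map of $(n-1)$-manifolds, by
Lemma~\ref{lem:celllike}. Over the complement it is bijective. By
Theorem~\ref{thm:approx}~(i) it is a near-homeomorphism. By
Theorem~\ref{thm:approx}~(ii) so is the projection
\[
 (Z\setminus\dd\Gamma)/\Gamma=\varprojlim N_k\to N_0=N.
\]
As $N$ is an $\ANR$, this projection is homotopic to a homeomorphism. Lifting the
homotopy gives an equivariant homeomorphism $h\colon Z\setminus\dd\Gamma\to\Omega$ at
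bounded distance from the projection to $\Omega$. Because the distance is bounded,
the extension of $h$ by the identity of $\dd\Gamma$ is continuous. It is a continuous
bijection of compact Hausdorff spaces.
\end{proof}

It remains to compare $Z$ with $\dd G$. Let $Y_0$ be the complement in $Y$ of the
open $\rho$-balls about the points of $\calv$, with its length metric $d_0$. The
action of $G$ on $Y_0$ is proper and cocompact, so $\dd G=\dd Y_0$. The boundary
sphere of $Y_0$ about $v$ is a copy of $L_v$, scaled by $\sinh\rho$. Fix a point
$x_0$ on the sphere about $o$.

For $z\in Z$ we define a path $c_z$ in $Y_0$. Let $c$ be the geodesic underlying $z$.
For each $w\in\calv$ whose open $\rho$-ball meets $c$, replace the part of $c$ in that
ball by a geodesic of $L_w$, drawn on the sphere, from the entry point to the exit
point. At $o$ we use $x_0$ as the entry point. If $z=(v,\lambda)$, the path ends with
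a geodesic ray in $L_v$ from the entry point to $\lambda$.

\begin{lemma}\label{lem:qg}
The paths $c_z$ are quasi-geodesic rays in $Y_0$, with constants independent of $z$.
\end{lemma}

\begin{proof}
Let $x,y$ be points of $c_z$. Put $x':=x$ if $x$ lies on an unchanged part of $c$.
Otherwise let $x'$ be a point of $c$ in the ball on whose boundary $x$ lies. Define
$y'$ in the same way. Then $d(x',y')\le d_0(x,y)+4\rho$. The part of $c_z$ from $x$ to
$y$ consists of pieces of $[x',y']$ and of arcs on the spheres about certain points
$w_1,\dots,w_m\in\calv$, where $m\le d(x',y')/\rho+2$.

The initial point of the $j$-th arc is either $x$, or it is joined to $x$ through
$x'$ by two geodesic segments that miss $w_j$. The same holds for its terminal point
and $y$. By (L1), the length of this arc in $L_{w_j}$ is at most
\[
 \theta_j+4\pi,\qquad\text{where }\theta_j:=d_{L_{w_j}}(\log_{w_j}x,\log_{w_j}y).
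\]
It therefore suffices to bound $\sum_j\theta_j$ linearly in $d_0(x,y)$. Let $\gamma$ be
a unit speed geodesic in $Y_0$ from $x$ to $y$. By (L2),
\[
 \sum_j\theta_j\le\int_0^{d_0(x,y)}\sum_j\frac{1}{\sinh d(\gamma(t),w_j)}\,dt.
\]
The points $w_j$ are $20\rho$-separated and lie within $\rho$ of the geodesic $c$. So a
ball of radius $R$ in $Y$ contains at most $R/\rho+2$ of them. Since
$d(\gamma(t),w_j)\ge\rho$, the integrand is bounded by a constant depending only on
$\rho$.
\end{proof}

\begin{proposition}\label{prop:beta}
The map $\beta\colon Z\to\dd G$ that sends $z$ to the end point of $c_z$ is a
$\Gamma$-equivariant homeomorphism. On $\dd L_v=\dd G_v$ it is the natural inclusion.
\end{proposition}

\begin{proof}
Equivariance and the last assertion follow from the definition. Let $z_i\to z$. By
Lemma~\ref{lem:qg}, continuity follows if there are arbitrarily distant points of
$c_z$ that, for large $i$, lie within a uniform distance of $c_{z_i}$. If $z$ is a
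ray, use (Z1) at points $z(s)$ in the interior of $Y_0$. If $z=(v,\lambda)$, use (Z2).
In that case $c_{z_i}$ and $c_z$ reach the sphere about $v$ at the same point, and then
follow geodesics in the hyperbolic space $L_v$ whose end points tend to $\lambda$.

Suppose $\beta(z)=\beta(z')$. Then $c_z$ and $c_{z'}$ have finite Hausdorff distance in
$Y_0$, hence in $Y$. If one of $z,z'$ is a ray, both paths are unbounded in $Y$. Then
$z$ and $z'$ are asymptotic rays from $o$, and so they are equal. Let $z=(v,\lambda)$
and $z'=(v',\lambda')$. The map $\log_v$ is Lipschitz on $Y_0$ by (L2), and it is
unbounded on the tail of $c_z$. If $v'\ne v$, it is bounded on the tail of $c_{z'}$ by
(L1), since that tail lies in a convex ball missing $v$. Hence $v=v'$. Applying
$\log_v$ to the tails now gives $\lambda=\lambda'$.

Thus $\beta$ is an embedding of a compact space, and in particular $G$ is not
elementary. The image contains the non-empty $G$-invariant set
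$\bigcup_{v\in\calv}\dd G_v$. This set is dense because $G$ acts minimally on $\dd G$.
So $\beta$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~C]
We have seen that $G$ is hyperbolic and satisfies (i). Assertion (ii) follows from
Propositions~\ref{prop:Z} and~\ref{prop:beta}.
\end{proof}

Both applications use the following standard consequence of quasi-convexity.

\begin{lemma}\label{lem:cocompact}
Let $G$ act properly and cocompactly on a locally compact space $X$. Then $\Gamma$
acts properly and cocompactly on $X\cup\Omega=\overline X\setminus\dd\Gamma$.
\end{lemma}

\begin{proof}
As a retract, $\Gamma$ is quasi-convex in $G$. Nearest point projection to $\Gamma$ is
coarsely defined and coarsely equivariant on $\overline G\setminus\dd\Gamma$, and hence
on $\overline X\setminus\dd\Gamma$. A subset is relatively compact in this space if and
only if its projection is bounded. Both assertions follow.
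\end{proof}

\section{Dimension four}

\begin{definition}\label{def:model}
A \emph{Bing link} is a link in $S^3$ obtained from the Hopf link in finitely many
steps. Each step replaces a component by its untwisted Bing double, or by some number
(possibly zero) of untwisted parallel copies. We require that a Bing doubling occurs
in the ancestry of every component.

Let $\call$ be a split union of Bing links whose components are grouped into $r\ge1$
pairs. In the exterior of $\call$, glue the two boundary tori of each pair so that
meridians and longitudes are interchanged. We call the resulting closed $3$-manifold
$N$ a \emph{model}. The dual graph of the tori gives an epimorphism from $\pi_1(N)$
to the free group $F$ of rank $r$. Let $\Omega\to N$ be the associated covering.
\end{definition}

The next result goes back to Freedman~\cite{Freedman}, and its proof is Bing's
shrinking argument~\cite{Bing}. We include the proof in the generality that we need.

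\begin{proposition}\label{prop:bing}
For every model, $\overline\Omega\cong S^3$.
\end{proposition}

\begin{proof}
Every component $\ell$ of $\call$ is unknotted, so its exterior is a solid torus
$T_\ell$. We call the link $\call\setminus\ell$ in $T_\ell$ the \emph{pattern} of $\ell$.
If $\ell'$ is paired with $\ell$, the gluing map extends to a homeomorphism from
$T_\ell$ to the tubular neighborhood of $\ell'$. Start with a tubular neighborhood $A_0$
of $\call$ and insert patterns repeatedly in this way. We get a decreasing sequence
$A_0\supset A_1\supset\cdots$ of finite unions of solid tori with
$\Omega=S^3\setminus\bigcap_jA_j$. The space $\overline\Omega$ is the end compactification
of $\Omega$, so it arises from $S^3$ by collapsing each component of $\bigcap_jA_j$ to
a point.

We claim that every pattern is obtained from the core of $T_\ell$ by steps of the
following kinds, each performed in a tubular neighborhood of an existing component:
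\begin{enumerate}
\item[(B)] replace the component by its Bing double;
\item[(P)] replace it by parallel copies;
\item[(M)] keep it, and add meridians of it or a link lying in a disjoint ball.
\end{enumerate}
Moreover, every component of the pattern has in its ancestry either a step (B) or a
curve that was added in a step (M).

To see this, follow the construction of the Bing link containing $\ell$, and look at the
pattern of the current ancestor of $\ell$. For the Hopf link it is the core. An operation
on another component is a step (B) or (P). If the ancestor is Bing doubled, then the two
new curves and the core of the old exterior form the Borromean rings. By their symmetry,
the new pattern arises by first applying (B) to the core and then inserting the old
pattern along one of the two resulting curves. If the ancestor is replaced by parallel
copies, the new pattern arises by first applying (M) and then inserting the old pattern
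along the core. The other split summands of $\call$ are added by (M). The last part of the
claim holds because some ancestor of $\ell$ was Bing doubled.

By Bing's shrinking criterion~\cite[Sections~5 and~9]{Daverman} it suffices to prove the
following. Given a component $T$ of $A_j$ and $\e>0$, there is a homeomorphism supported
in $T$ after which the components of $A_{j'}\cap T$ have diameter less than $\e$, for some
$j'$. First squeeze $A_{j+1}\cap T$ into a thin solid torus about the core of $T$. We take
this torus so thin that meridian disks $\Delta_1,\dots,\Delta_m$, with $m\ge3$, cut it into
pieces of diameter less than $\e/2$. It is then enough to make each deep torus meet at
most one of these disks.

We will keep every torus that we treat in such a position that it meets the $\Delta_i$ in
meridian disks of its own. Reading the indices along its core gives a cyclic word. We also
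keep this word \emph{unimodal}, that is, a non-decreasing word followed by a non-increasing
one. The initial word $12\cdots m$ is unimodal. Steps (P) and (M) can be positioned so that
the parallel copies and the retained core keep the old word, while the added curves miss all
the disks.

Consider a step (B) in a torus whose word has $k\ge2$ distinct letters. The occurrences of
the smallest letter are cyclically consecutive, and so are those of the largest letter. Cut
the core just before each of these two blocks. Each of the two arcs reads a monotone word
with at most $k-1$ distinct letters. Place the clasps of the Bing double at the two cuts.
Each new torus then runs forth and back along one arc. So its word is unimodal and has at
most $k-1$ distinct letters.

Each of these moves is supported in the torus being treated. Once a torus meets at most one
disk, we leave its contents alone. By the claim, every component of $A_{j+m}\cap T$ then
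meets at most one disk.
\end{proof}

\begin{proposition}\label{prop:filling}
Let $N$ be a model, and let $G$ be the group that Theorem~C associates to $\Omega\to N$. Then
$G$ is torsion-free and hyperbolic, and $\dd G\cong S^3$. If $G$ is the fundamental group of a
closed aspherical homology $\ANR$-manifold, then $N$ bounds a compact orientable topological
$4$-manifold $W$ such that the classifying map $N\to BF$ extends to a homotopy equivalence
$W\to BF$.
\end{proposition}

\begin{proof}
Theorem~C applies by Proposition~\ref{prop:bing}. The group $G$ is torsion-free because $F$ and
the kernel of $G\to F$ are.

Let $X$ be the universal covering of the homology manifold. It has dimension four, since
$\dd G\cong S^3$ makes $G$ a Poincar\'e duality group of dimension four.
By~\cite[Theorem~2.4 and Proposition~2.5]{BLW}, $\overline X$ is a homology $\ANR$-manifold with
boundary $\dd G$, and $\dd G$ is a $Z$-set. Hence $X\cup\Omega$ is contractible. By
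Lemma~\ref{lem:cocompact} the group $F$ acts on it properly and cocompactly, and therefore also
freely. So $V:=(X\cup\Omega)/F$ is a compact homology $\ANR$-manifold with boundary $N$, and
$N\to BF$ extends to a homotopy equivalence $V\to BF$.

By~\cite[Lemma~1.5]{BLW}, $\widehat V:=V\cup_NN\times[0,1)$ is a connected four-dimensional
homology $\ANR$-manifold. It has an open subset that is a manifold, so its Quinn obstruction
is $1$. Quinn's resolution theorem holds in dimension four without assumptions on the
fundamental group~\cite[Theorem~1.1]{QuinnRes}, \cite[Section~2.6]{QuinnIII}. It provides a
$4$-manifold $\widehat W$ and a cell-like map $f\colon\widehat W\to\widehat V$. By
Theorem~\ref{thm:approx}~(i) we may assume that $f$ is a homeomorphism over $N\times(0,1)$.
Then $W:=f^{-1}(V\cup N\times[0,1/2])$ is a compact manifold with boundary $N$. It maps to
$V\cup N\times[0,1/2]$ by a cell-like map of $\ANR$s, which is a homotopy equivalence.

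It remains to check orientability. The plumbing description below is oriented, and we take the
gluings in Definition~\ref{def:model} to be compatible with the orientation of the link exterior,
so $N$ is orientable. Since $\pi_1(N)\to\pi_1(W)$ is onto, $W$ is orientable as well.
\end{proof}

Let $D$ be a compact connected oriented smooth $4$-manifold with boundary. A \emph{hyperbolic
family} in $D$ consists of framed immersed spheres $a_1,b_1,\dots,a_k,b_k$ with vanishing
self-intersection numbers such that, over $\IZ\pi_1(D)$,
\[
 \lambda(a_i,b_j)=\delta_{ij},\qquad\lambda(a_i,a_j)=\lambda(b_i,b_j)=0.
\]
Let $D^+$ be the space obtained from $D$ by attaching $3$-cells along these spheres.

We recall how the models arise. For any fundamental group, a hyperbolic family is represented by
$S^2\vee S^2$-like capped gropes of height at least one, with disjoint embedded bodies, whose only
singularities are double points among the caps. See~\cite[Sections~2.4, 5.1 and Chapter~12]{FQ}
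and the accounts in~\cite{CF} and~\cite[Section~7]{FK}. (One replaces Whitney disks for the excess
intersections by disjoint capped gropes and performs the Whitney moves across these.) After adding
a trivial handle and making a finger move if necessary, we may assume that there is at least one
double point.

Join the $k$ gropes by a tree of arcs and let $E\subset\inti D$ be a regular neighborhood of the
union. Then $E$ is obtained from a boundary connected sum of $k$ punctured copies of
$S^2\times S^2$ by one plumbing for each double point. Before plumbing, the boundary is $S^3$, and
the belt circles of the caps form a split union of Bing links. Indeed, each $S^2\vee S^2$
contributes a Hopf link, and a surface stage of genus $g$ replaces the corresponding component by
the Bing doubles of $g$ parallel copies. A plumbing removes neighborhoods of parallel copies of two
belt circles and glues the resulting tori, interchanging meridians and longitudes. Thus:
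\begin{enumerate}[(E1)]
\item $N:=\dd E$ is a model, and its epimorphism to $F$ is $\pi_1(N)\to\pi_1(E)$;
\item $E\simeq BF\vee\bigvee_{2k}S^2$, and these spheres are freely homotopic in $D$ to the $a_i$
      and $b_i$.
\end{enumerate}

\begin{theorem}\label{thm:reduction}
For every hyperbolic family in $D$ there is a torsion-free hyperbolic group $G$ with
$\dd G\cong S^3$ that has the following property. If $G$ is the fundamental group of a closed
aspherical homology $\ANR$-manifold, then there are a compact oriented topological $4$-manifold
$D'$ with $\dd D'=\dd D$ and a homotopy equivalence $D'\to D^+$ that is the identity on $\dd D$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:filling} to $N=\dd E$. If $G$ is realized, we obtain $W$, and we put
$D':=(D\setminus\inti E)\cup_NW$. Up to homotopy equivalence relative to $\dd D$, this is the
homotopy pushout of
\[
 D\setminus\inti E\longleftarrow N\longrightarrow BF.
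\]
By (E1) the map $N\to BF$ factors through $E$. So this is also the homotopy pushout of
$D\leftarrow E\to BF$. By (E2) the latter is $D^+$.
\end{proof}

The following is the proposition ``The marked chamber'' in~\cite[Section~2]{OPD}.

\begin{theorem}[OpenAI]\label{thm:chamber}
There are a compact connected oriented smooth $4$-manifold $D$ with connected boundary, a finitely
generated free group $\Pi$, and a map $c\colon D\to B\Pi$ inducing an isomorphism on fundamental
groups, such that:
\begin{enumerate}[(i)]
\item $\pi_2(D)$ has a basis represented by a hyperbolic family, and $D^+\simeq B\Pi$;
\item there is no compact oriented topological $4$-manifold $D'$ with boundary $\dd D$ that admits
      a homotopy equivalence $D'\to B\Pi$ whose restriction to $\dd D$ is homotopic to
      $c|_{\dd D}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~A]
Let $G$ be the group given by Theorem~\ref{thm:reduction} for the hyperbolic family in
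Theorem~\ref{thm:chamber}. The map $c$ extends to a homotopy equivalence $D^+\to B\Pi$. If $G$ were
the fundamental group of a closed aspherical homology $\ANR$-manifold, the composite
$D'\to D^+\to B\Pi$ would contradict Theorem~\ref{thm:chamber}~(ii). Closed topological manifolds
are homology $\ANR$-manifolds, so they are excluded too.
\end{proof}

\section{Groups with torsion}

Let $n\ge6$ and $n\equiv2\bmod4$. Cappell~\cite{Cappell} constructed a closed smooth manifold $N$
that is homotopy equivalent to $\IR P^{n-1}\#\IR P^{n-1}$ and is not, even topologically, a
non-trivial connected sum. Its fundamental group is the infinite dihedral group
$\Gamma=\langle a\rangle*\langle b\rangle$, where $a^2=b^2=1$. Let $\Omega$ be its universal covering.
The double covering $\Omega/\langle ab\rangle$ of $N$ is homotopy equivalent to $S^{n-2}\times S^1$.
It is therefore homeomorphic to $S^{n-2}\times S^1$, whose topological structure set is trivial.
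Hence $\overline\Omega\cong S^{n-1}$.

\begin{proof}[Proof of Theorem~B]
Let $G$ be the group that Theorem~C associates to $\Omega\to N$. The preimage $G_0$ of
$\langle ab\rangle$ under the retraction is torsion-free and has index two. Suppose that $G$ acts
properly and cocompactly on a contractible manifold $M$. We will show that $N$ is a non-trivial
connected sum.

The quotient $M/G_0$ is a closed aspherical manifold, necessarily of dimension $n$. By the last part
of the proof of~\cite[Theorem~A]{BLW}, we have $(\overline M,\dd G)\cong(D^n,S^{n-1})$. The action of
$G$ extends to $\overline M$. The involution $a$ acts freely on $\dd G=\overline\Omega$, since it acts
freely on $\Omega$ and interchanges the two ends. So in the sphere $\overline M/\dd G$ the collapsed
point is an isolated fixed point of $a$. By Smith theory the fixed set is a mod~$2$ cohomology
manifold with the mod~$2$ cohomology of a sphere. Hence it consists of two points, and $a$ has
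exactly one fixed point $x_a$ in $M$.

Put $P_a:=\dd G/\langle a\rangle$. This is the boundary of the one-ended manifold
$U:=(\overline M\setminus\{x_a\})/\langle a\rangle$. The double covering of $U$ is a punctured disk. So
$P_a\to U$ is a homotopy equivalence, and the fundamental group at the end of $U$ is stable and maps
isomorphically to $\pi_1(U)=\IZ/2$. By the open collar theorem~\cite{SiebCollar}, which holds for
topological manifolds by~\cite{KS}, we get $U\cong P_a\times[0,\infty)$. Thus $x_a$ has arbitrarily
small $a$-invariant closed ball neighborhoods $B_a$ with bicollared boundary and with
$\dd B_a/\langle a\rangle\cong P_a$. Define $x_b$, $P_b$ and $B_b$ in the same way. Take the balls so
small that all their distinct $\Gamma$-translates are disjoint.

The manifold with boundary $M\cup\Omega$ is contractible. By Lemma~\ref{lem:cocompact} the group
$\Gamma$ acts on it properly and cocompactly. The action is free away from the orbits of $x_a$ and
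$x_b$. Remove the interiors of all translates of $B_a$ and $B_b$ and divide by $\Gamma$. The result is
a compact manifold with boundary $N\sqcup P_a\sqcup P_b$. By general position it contains a locally
flat arc from $P_a$ to $P_b$ that lifts to an arc from $B_a$ to $B_b$. Removing an open tubular
neighborhood of this arc leaves a cobordism $V$ from $N$ to $N':=P_a\#P_b$.

Let $R\subset M$ be the union of the translates of the two balls and of the lifted tube. These pieces
are joined in the pattern of the Bass-Serre tree of $\langle a\rangle*\langle b\rangle$, which is a line.
So $R$ is contractible, and its frontier, the $\Gamma$-covering $\widetilde N'$ of $N'$, is simply
connected. The $\Gamma$-covering $\widetilde V$ of $V$ is simply connected by general position, and
$\Omega$ is simply connected by definition. Excision gives
\[
 H_*(\widetilde V,\widetilde N')\cong H_*(M\cup\Omega,R)=0.
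\]
Hence $N'\to V$ is a homotopy equivalence. By Poincar\'e duality so is $N\to V$. Since
$\Wh(\IZ/2*\IZ/2)=0$ and $n\ge6$, the topological $s$-cobordism theorem~\cite{KS} gives
$N\cong P_a\#P_b$. Both summands have fundamental group $\IZ/2$. This contradicts the choice of $N$.
\end{proof}

\section{Dimension five}\label{sec:five}

We now prove the case announced in~\cite{FLW}. As in that paper, the idea is to pass to a product.
The existence theorem for homology manifolds~\cite{BFMW}, on which~\cite[Theorem~1.2]{BLW} is based,
requires the Spivak fibration to reduce to a stable Euclidean bundle; see the erratum to~\cite{BFMW}
and~\cite{HLWW}. We first check this condition, in a way that also covers $n\ge6$.

\begin{lemma}\label{lem:spivak}
Let $G$ be a torsion-free hyperbolic group with $\dd G\cong S^{n-1}$. Then the Spivak fibration of $BG$
reduces to a stable Euclidean bundle.
\end{lemma}

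\begin{proof}
Let $P$ be a Rips complex of $G$ with large parameter. By~\cite{Klein} the stable Spivak fibration is
the Borel construction on the dualizing spectrum $D_G$, the spectrum of $G$-maps from $P_+$ to
$\Sigma^\infty G_+$. The action on $P$ is free and cocompact, so $D_G$ is the spectrum of compactly
supported maps from $P$ to the sphere spectrum. Both $\overline P$ and $\dd G$ are compact $\ANR$s
(see~\cite[Theorem~2.4]{BLW}). Hence $D_G$ is the Spanier-Whitehead dual of $\overline P/\dd G$,
compatibly with the $G$-actions. As $\overline P$ is contractible, the $G$-maps
\[
 \overline P/\dd G\longleftarrow\overline P\cup\operatorname{cone}(\dd G)\longrightarrow\Sigma\dd G
\]
are homotopy equivalences. So the Spivak fibration is the stable inverse of the spherical fibration of
the $\IR^n$-bundle over $P/G$ whose fiber is the open cone on $\dd G$.
\end{proof}

\begin{theorem}\label{thm:five}
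A torsion-free hyperbolic group $G$ with $\dd G\cong S^4$ is the fundamental group of a closed
aspherical $5$-manifold.
\end{theorem}

\begin{proof}
The group $G\times\IZ$ is a Poincar\'e duality group of dimension six with a finite classifying space.
It satisfies the assumptions on the assembly maps in~\cite[Theorem~1.2]{BLW}, and its Whitehead group
vanishes~\cite{BL}. By that theorem and Lemma~\ref{lem:spivak} there is a closed six-dimensional homology
$\ANR$-manifold $X\simeq BG\times S^1$ with the disjoint disk property.

A product of two groups with $\mathcal Z$-structures has a $\mathcal Z$-structure whose boundary is the
join of the two boundaries~\cite{Tirel}. So $G\times\IZ$ has one with boundary $\dd G*S^0\cong S^5$. By
boundary swapping~\cite[Lemma~1.4]{Bestvina}, the universal covering of $X$ has a finite-dimensional
$\ANR$ compactification whose remainder is a $Z$-set homeomorphic to $S^5$.
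By~\cite[Proposition~2.5 and Corollary~1.6]{BLW} the Quinn obstruction of $X$ is $1$. So $X$ is a manifold
by~\cite[Theorem~1.3]{BLW}.

The infinite cyclic covering of $X$ with fundamental group $G$ has the homotopy type of a finite complex,
and $\Wh(G\times\IZ)=0$. By Farrell's fibering theorem~\cite{Farrell}, in its topological version~\cite{KS},
the $6$-manifold $X$ fibers over $S^1$ with fiber a closed $5$-manifold homotopy equivalent to $BG$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Statement (i) fails for $n=4$ by Theorem~A. For $n=1$ the group is $\IZ$. Statement (i) holds for $n=2$
by~\cite{CJ,Gabai}, for $n=3$ by~\cite{OCannon}, and for $n=5$ by Theorem~\ref{thm:five}. For $n\ge6$ it
holds by~\cite[Theorem~A]{BLW} together with Lemma~\ref{lem:spivak}.
\end{proof}

\section{Open questions}

Our methods leave the following two points undecided.

\begin{enumerate}[(i)]
\item Does Theorem~B hold for every $n\ge5$?
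\item Does every torsion-free hyperbolic group with boundary $S^3$ have a subgroup of finite index that
      is the fundamental group of a closed aspherical manifold? The obstruction used here need not
      survive in finite coverings, since the canonical surgery problems become solvable in a double
      covering~\cite{Krushkal}.
\end{enumerate}

\end{document}
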